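\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\gH}{\mathfrak H}
\newcommand{\ao}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bc}{\mathbf c}
\newcommand{\dd}{\mathrm d}
\newcommand{\Vext}{V_{\rm ext}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xin}{\xi_{\rm in}}
\newcommand{\xout}{\xi_{\rm out}}
\newcommand{\la}{\langle}
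\newcommand{\ra}{\rangle}

\begin{document}

\title{The excitation spectrum of trapped Bose gases with general repulsive interactions in the Gross--Pitaevskii regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ trapped bosons in $\R^3$ with pair interaction $N^2V(N(x-y))$, where $V\ge0$ is any even potential with finite scattering length. Hard spheres are included. We prove Bogoliubov's formula for all excitation energies $\Lambda\ll N$, which is the full range conjectured by Grech and Seiringer. Under a mild decay condition on $V$ the error is $O(\Lambda^{3/2}N^{-1/2})$, and we show that this cannot be improved in general.
\end{abstract}

\maketitle

\section{Introduction}

According to Bogoliubov \cite{Bog}, the low-lying excitation energies of a weakly interacting Bose gas are sums of energies of independent quasi-particles. In the mean-field regime this was proved by Seiringer \cite{Sei} and Grech--Seiringer \cite{GS}, with an error $O(\Lambda^{3/2}N^{-1/2})$ below the energy $\Lambda$. Grech and Seiringer conjectured that the formula also holds in the Gross--Pitaevskii regime, with relative error $o(1)$ for all $\Lambda\ll N$ \cite[Conjecture 1]{GS}.

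For energies up to a small power of $N$, and for integrable, radial, compactly supported interactions, this was shown on the torus by Boccato--Brennecke--Cenatiempo--Schlein \cite{BBCS}. Trapped systems were treated by Nam--Triay \cite{NT} and Brennecke--Schlein--Schraven \cite{BSS}. Nam and Triay expected that a finite scattering length should be the only requirement on the repulsive interaction. Here we confirm this, cover the whole conjectured range of energies, and obtain the same error as in the mean-field regime.

\subsection{Model}
On $\bigotimes^N_{\rm sym}L^2(\R^3)$ consider
\begin{equation}\label{eq:HN}
H_N=\sum_{i=1}^Nh_i+\sum_{i<j}N^2V(N(x_i-x_j)),\qquad h=-\Delta+\Vext .
\end{equation}
We assume that
\begin{align}
&0\le \Vext\in L^1_{\rm loc}(\R^3),\qquad \Vext(x)\to\infty\text{ as }|x|\to\infty,\label{eq:A1}\\
&V:\R^3\to[0,\infty]\text{ is measurable and even},\qquad 0<\ao<\infty,\label{eq:A2}
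\end{align}
where the scattering length $\ao$ is given by
\begin{equation}\label{eq:a}
8\pi\ao=\inf_{\omega\in\dot H^1(\R^3)}\int\big(2|\nabla\omega|^2+V|1-\omega|^2\big).
\end{equation}
We define $H_N$ by its closed quadratic form on all symmetric $H^1$ functions with finite potential energy. Its eigenvalues, repeated according to multiplicity, are $\lambda_1(H_N)\le\lambda_2(H_N)\le\cdots$.

The problem \eqref{eq:a} has a unique minimizer $\omega$, and $\sigma=-2\Delta\omega$ is a positive measure of mass $8\pi\ao$ (see Section \ref{sec:path}). The tail of $V$ enters our estimates through
\begin{equation}\label{eq:tau}
\tau_N=\int\min\{1,|x|^2/N^2\}\,\dd\sigma(x),
\end{equation}
which tends to $0$ as $N\to\infty$. We have $\tau_N=O(N^{-2})$ if $V$ has compact support, and $\tau_N=O(N^{-1/2})$ if $|x|^{1/2}V$ is integrable outside some ball.

The Gross--Pitaevskii functional $\cE_{\rm GP}(u)=\la u,hu\ra+4\pi\ao\int|u|^4$ has a unique positive normalized minimizer $\varphi_\infty$ (see \cite{LSY}). Write $e_{\rm GP}=\cE_{\rm GP}(\varphi_\infty)$ and $\mu_\infty=e_{\rm GP}+4\pi\ao\int\varphi_\infty^4$. Then $\varphi_\infty$ is the ground state of
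$$D_\infty=h+8\pi\ao\varphi_\infty^2-\mu_\infty,$$
with eigenvalue $0$ and a spectral gap $d_\infty>0$.

\subsection{Main results}
Let $0<e_1\le e_2\le\cdots$ be the eigenvalues of
$$E_\infty=\big(D_\infty^{1/2}(D_\infty+16\pi\ao\varphi_\infty^2)D_\infty^{1/2}\big)^{1/2}\quad\text{on }\{\varphi_\infty\}^\perp .$$
Let $0=\nu_1<\nu_2\le\cdots$ be the finite sums $\sum_in_ie_i$ with $n_i\in\{0,1,\dots\}$, repeated according to multiplicity.

\begin{theorem}[Excitation spectrum]\label{thm:main}
Assume \eqref{eq:A1} and \eqref{eq:A2}. There are constants $C,\delta_0>0$, depending only on $V$ and $\Vext$, such that
\begin{equation}\label{eq:main}
\big|\lambda_j(H_N)-\lambda_1(H_N)-\nu_j\big|\le C\Big(\frac{\nu_j^{3/2}}{\sqrt N}+\tau_N\nu_j\Big)
\end{equation}
for all $N\ge C$ and all $j$ with $\min\{\nu_j,\lambda_j(H_N)-\lambda_1(H_N)\}\le\delta_0N$.
\end{theorem}

In particular, the relative error tends to zero uniformly below any energy $o(N)$. This proves \cite[Conjecture 1]{GS}.

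\begin{theorem}[Optimality]\label{thm:sharp}
There are a bounded smooth perturbation $\Vext$ of a harmonic potential and a number $\ao>0$ with the following property. If $V$ satisfies \eqref{eq:A2}, has compact support and has scattering length $\ao$, then for some $\delta_*>0$ and infinitely many $j$,
$$\limsup_{N\to\infty}\sqrt N\,\big(\lambda_j(H_N)-\lambda_1(H_N)-\nu_j\big)\le-\delta_*\nu_j^{3/2}.$$
\end{theorem}

These statements compare with earlier work as follows.

\begin{itemize}
\item The result of \cite{NT} has error $O(\Lambda N^{-1/16})$ for $\Lambda\le N^{1/16}$. It requires $V\in L^1$ to be radial and compactly supported, and $\Vext$ to grow at most exponentially. The assumptions of \cite{BSS} are stronger, but that paper also identifies the second-order term of the ground state energy.
\item On the torus, shorter proofs of the result of \cite{BBCS} are given in \cite{HST,Bro}, and the ground state energy is expanded to third order in \cite{COSS}. Reichmann--Triay \cite{RT} allow even $V\in L^1$ with $\int_{|x|>R}V=O(R^{-1-\epsilon})$. They obtain the error $O(\Lambda N^{-\kappa})$ for $\Lambda\le N^\kappa$, with some $\kappa<1/13$.
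\item For hard spheres, a second-order upper bound on the ground state energy in the Gross--Pitaevskii regime is proved in \cite{BCOPS}. The Lee--Huang--Yang formula in the thermodynamic limit follows from \cite{FS2} and \cite{BBCOS}. We know of no earlier derivation of the individual excitation energies for a hard core in the Gross--Pitaevskii regime.
\end{itemize}

\subsection{Proof strategy}
We truncate $V$ and prove estimates that are uniform in the truncation. They involve the scattering measure $\sigma$, but never $\int V$. We remove the condensate with the map of \cite{LNSS} and, as in \cite{NT}, use an exact Bogoliubov transformation on the untruncated Fock space. There are three further ingredients.

\medskip\noindent{\bf Two squares.} We split off a nonnegative part $\cV$ of the interaction, as in \cite{BFS,FS1}. After one Bogoliubov transformation, what remains is a constant plus $(1+X)^*A(1+X)$, up to a small relative error. Here $A-1$ is the diagonal Bogoliubov Hamiltonian, and $X$ has size $(n/N)^{1/2}$ on states with $n$ excitations. This replaces the cubic unitary transformation of \cite{BBCS,NT,BSS}. Other ways of replacing unitary transformations by squares appear in \cite{Bro,BBCO}. The factorization, and the treatment of the exchange terms it produces, are modelled on the theory of point interactions and interior-boundary conditions; see \cite{LaSc}.

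\medskip\noindent{\bf Localization.} The usual localization in the number of excitations \cite{LSo,LNSS} has an error proportional to $\int V$. In the interaction of a given pair, we instead localize the number of excitations among the other $N-2$ particles. This number commutes with the pair potential.

\medskip\noindent{\bf Comparison of potentials.} We can make $\cV$ small on trial states only if the potential is soft. We therefore join $V$ to a soft potential with the same scattering length, by interpolating the scattering solutions linearly. Along this path the eigenvalues decrease by at most $O(\Lambda N^{-1}\log N)$. The proof uses a differential inequality for the pair density, of the type introduced in \cite{HO}. In this way no trial state has to satisfy the hard-core condition.

\medskip\noindent{\bf Organization of the paper.} Section \ref{sec:pre} treats the scattering problem and the condensate. Sections \ref{sec:quad} and \ref{sec:exc} analyze the quadratic and cubic terms, and Section \ref{sec:comp} contains the comparison of potentials. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:spec} and \ref{sec:sharp}.

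\medskip\noindent{\bf Notation.} The number $N$ is always large. Constants depend only on $V$ and $\Vext$ unless indicated. We write $B\lesssim B'$ for $B\le CB'$, and $B\simeq B'$ if also $B'\lesssim B$. We put $\la B\ra_\xi=\la\xi,B\xi\ra$ and $\|u\|_h^2=\la h+1\ra_u$. The norm of an operator from $L^p$ to $L^q$ is $\|\cdot\|_{p\to q}$.

\section{Preliminaries}\label{sec:pre}

\subsection{A path of bounded potentials}\label{sec:path}
Let $V_m=\min\{V,m\}\1_{|x|\le m}$, with scattering length $\ao_m$ and minimizer $\omega_m$ in \eqref{eq:a}. It is standard that $\omega_m\ge0$ is even, that $\sup\omega_m<1$, and that
$$\sigma_m:=-2\Delta\omega_m=V_m(1-\omega_m),\qquad\int\sigma_m=8\pi\ao_m .$$
By weak compactness and Fatou's lemma, $\ao_m\uparrow\ao$ and $\omega_m$ converges weakly to a minimizer $\omega$ of \eqref{eq:a}, which is unique by strict convexity. Both terms in \eqref{eq:a} are lower semicontinuous along this sequence, so each converges. Thus $\omega_m\to\omega$ in $\dot H^1\subset L^6$, and $V_m(1-\omega_m)^2$ converges in $L^1$. Testing
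$$\sigma_m=V_m(1-\omega_m)^2+2|\nabla\omega_m|^2-\Delta(\omega_m^2)$$
with a smooth cut-off to $\{|x|>R\}$ shows that $(\sigma_m)$ is tight. Hence $\sigma_m\to\sigma$ against bounded continuous functions. In particular $\sigma$ has mass $8\pi\ao$, and $\sigma\le V\dd x$ on open sets where $V$ is integrable.

Write $H_N[v]$ for \eqref{eq:HN} with pair potential $v(x_i-x_j)$. For fixed $N$ and $j$, monotone convergence of forms and compactness of the resolvent of $h$ give $\lambda_j(H_N[N^2V_m(N\cdot)])\uparrow\lambda_j(H_N)$. It therefore suffices to treat
$$v_0=N^2V_m(N\cdot),$$
with constants independent of $m$. We take $m\ge N$ so large that $\Phi_0=N^3\sigma_m(N\cdot)$ satisfies
\begin{equation}\label{eq:tail}
8\pi\ao-\int\Phi_0+\int\Phi_0(x)\min\{1,|x|^2\}\dd x\le\tau:=\tau_N+N^{-2}.
\end{equation}

With $k=N/(2\ao)$ and $t\in[0,1]$, define
\begin{gather*}
\Phi_1=k^2(k^2-\Delta)^{-1}\Phi_0,\qquad\Phi_t=(1-t)\Phi_0+t\Phi_1,\\
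W_t=(-2\Delta)^{-1}\Phi_t,\qquad f_t=1-W_t/N,\qquad v_t=\Phi_t/(Nf_t).
\end{gather*}
For $t=0$ this agrees with the definition of $v_0$. We have $2\Delta f_t=v_tf_t$. Since $W_1=\frac{1-e^{-k|x|}}{8\pi|x|}*\Phi_0\le N/2$,
\begin{equation}\label{eq:path}
v_1\le\frac{2\Phi_1}N,\qquad\partial_tf_t=\frac{\Phi_1}{2k^2N}\ge0,\qquad\Phi_1-\Phi_0=k^{-2}\Delta\Phi_1,\qquad\|\Phi_1\|_2\lesssim N^{3/2}.
\end{equation}
Each $v_t$ is bounded, although not uniformly in $m$.

We call $\Phi$ \emph{admissible} if it is a convex combination of $0$, $\Phi_0$ and $\Phi_1$. Then $\Phi\ge0$ is even and bounded, $\int\Phi\le8\pi\ao$, and $W=(-2\Delta)^{-1}\Phi$ satisfies $0\le W\le N$.

\subsection{The condensate}
Let $\varphi\ge0$ be a normalized minimizer of $\cE_{\rm H}(u)=\la h\ra_u+\frac12\int|u|^2(\Phi_0*|u|^2)$. It solves
$$D\varphi=0,\qquad D=h+\Phi_0*\varphi^2-\mu .$$
By Young's inequality, $\cE_{\rm H}(\varphi)\le e_{\rm GP}$ and $0\le\mu\le2e_{\rm GP}$. Put $Q=1-|\varphi\ra\la\varphi|$ and $\gH_+=QL^2(\R^3)$. The objects $\varphi$ and $D$ stay fixed when $\Phi$ varies. For admissible $\Phi$ define on $\gH_+$
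$$Ku=K_\Phi u=Q\varphi\,\big(\Phi*(\varphi u)\big),\qquad E=\big(D^{1/2}(D+2K)D^{1/2}\big)^{1/2}.$$

\begin{lemma}[One-body estimates]\label{lem:one}
We have $\|\varphi\|_\infty+\|K\|\lesssim1$, $\|\varphi-\varphi_\infty\|_h\lesssim\tau$, and
\begin{gather}
\int(|\nabla\varphi|^2+\Vext\varphi^2)|u|^2\lesssim\|u\|^2_{H^1},\label{eq:cacc}\\
\pm(\Phi_1-\Phi_0)*\varphi^2\lesssim N^{-2}(h+1),\qquad\pm(K_{\Phi_1}-K_{\Phi_0})\lesssim N^{-2}(h+1).\label{eq:01}
\end{gather}
For admissible $\Phi$ we have $D+2K\simeq D\simeq h+1$ as forms on $\gH_+$. For $\Phi\in\{\Phi_0,\Phi_1\}$, the eigenvalues of $E$ are $\tilde e_i=e_i(1+O(\tau))$, uniformly in $i$. Finally, for $t>0$ and $z\ge2$,
\begin{equation}\label{eq:heat}
\|e^{-tD}\|^2_{2\to\infty}\lesssim1+t^{-3/2},\qquad\|(D+1)^{-1/2}(D+z)^{-1/2}\|^2_{2\to\infty}\lesssim z^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $e^{-tD}$ is dominated by that of $e^{t\mu}e^{t\Delta}$, so $\varphi=e^{-D}\varphi$ is uniformly bounded. Testing $D\varphi=0$ with $\varphi|u|^2$ bounds the left side of \eqref{eq:cacc} by $\mu\|\varphi u\|^2+2\|u\nabla\varphi\|\|\varphi\nabla u\|$, which gives \eqref{eq:cacc}. The same holds for $\varphi_\infty$. In particular, multiplication by $\varphi$ or $\varphi_\infty$ is bounded on $H^1$.

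Let $\delta_rF=F(\cdot+r)-F$. Since $\Phi_0$ is even,
$$\la F_1,\Phi_0*F_2\ra-\la F_1,F_2\ra\int\Phi_0=-\frac12\int\Phi_0(r)\la\delta_rF_1,\delta_rF_2\ra\dd r .$$
Put $[F_1,F_2]=\sup_r\int(|F_1||F_2(\cdot+r)|+|\nabla F_1||\nabla F_2(\cdot+r)|)$. By \eqref{eq:tail} and \eqref{eq:path},
\begin{equation}\label{eq:delta}
|\la F_1,\Phi_0*F_2-8\pi\ao F_2\ra|\lesssim\tau[F_1,F_2],\qquad|\la F_1,(\Phi_1-\Phi_0)*F_2\ra|\lesssim N^{-2}[F_1,F_2].
\end{equation}
By \eqref{eq:cacc}, both $[|u|^2,\varphi^2]$ and $[\varphi u,\varphi u]$ are $O(\|u\|_{H^1}^2)$. This proves \eqref{eq:01}.

The gap of $D_\infty$, the inequality $\la\varphi,\varphi_\infty\ra\ge0$, the minimality of $\varphi$ and \eqref{eq:delta} give
$$\|\varphi-\varphi_\infty\|_h^2\lesssim\la D_\infty\ra_\varphi\le\cE_{\rm GP}(\varphi)-e_{\rm GP}\lesssim\tau[\varphi^2-\varphi_\infty^2,\varphi^2+\varphi_\infty^2]\lesssim\tau\|\varphi-\varphi_\infty\|_h .$$
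So $\|\varphi-\varphi_\infty\|_h+|\mu-\mu_\infty|\lesssim\tau$. The map
$$Ou=u-\frac{\la\varphi,u\ra}{1+\la\varphi,\varphi_\infty\ra}(\varphi+\varphi_\infty)$$
is unitary from $\{\varphi_\infty\}^\perp$ to $\gH_+$, and $\|Ou-u\|_h\lesssim\tau\|u\|$. Let $\Phi\in\{\Phi_0,\Phi_1\}$. By \eqref{eq:delta} and Sobolev's inequality, the forms $O^*DO$ and $O^*(D+2K)O$ lie between $1-C\tau$ and $1+C\tau$ times $D_\infty$ and $D_\infty+16\pi\ao\varphi_\infty^2$, respectively. This gives the form equivalences, which extend to admissible $\Phi$ by convexity. It also gives the eigenvalue estimate, because the numbers $1/\tilde e_i$ are the singular values of $(D+2K)^{-1/2}D^{-1/2}$.

Kernel domination and $D\ge0$ imply $\|e^{-tD}\|_{1\to\infty}\lesssim1+t^{-3/2}$. Now \eqref{eq:heat} follows from $\|T\|^2_{2\to\infty}=\|TT^*\|_{1\to\infty}$ and
\[(z-1)(D+1)^{-1}(D+z)^{-1}=\int_0^\infty(e^{-t}-e^{-zt})e^{-tD}\dd t.\qedhere\]
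\end{proof}

\subsection{Complete condensation}
We need a version of the condensation theorem of Lieb--Seiringer \cite{LS} for non-radial potentials, with a gap that does not depend on the truncation. The proof follows the ideas of \cite{Dys,LS}.

\begin{lemma}\label{lem:BEC}
For every $\eps>0$ there is $m'$ such that, with $v'=N^2V_{m'}(N\cdot)$ and $N$ large,
$$H_N[v']\ge N(e_{\rm GP}-\eps)+d_\infty\sum_{i=1}^NQ_i .$$
\end{lemma}

\begin{proof}
Fix $m'$ and $0<\vartheta<1/2$. Put $g=4\pi\ao_{m'}(1-2\vartheta)$, $\ell=N^{-2/5}$ and $f'=1-\omega_{m'}(N\cdot)$. On the ball $B=B(0,\ell)$ we have, for $u=f'F$,
$$\int_B\big(|\nabla u|^2+\tfrac12v'|u|^2\big)=\int_Bf'^2|\nabla F|^2+\int_{\partial B}f'\partial_nf'\,|F|^2\ge\frac{4\pi\ao_{m'}-o(1)}{N|B|}\int_B|u|^2 .$$
Here we used $C_{m'}^{-1}\le f'\le1$, the asymptotics $f'\partial_nf'=(\ao_{m'}+o(1))/(N\ell^2)$ on $\partial B$, and the Poincar\'e inequality with boundary average. The latter costs only $o(1)$ because $N\ell\to\infty$.

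Given a configuration, let $I$ be the set of particles whose distance to all others exceeds $2\ell$. Define $I_i$ in the same way after deleting particle $i$, and let $\Omega_i=\bigcup_{j\in I_i}B(x_j,\ell)$. These balls are disjoint and do not depend on $x_i$. Also $I_i\supset I\setminus\{i\}$ and $|\Omega_i|\lesssim N^{-1/5}$. In the variable $x_i$, the form of $h_i+\frac12\sum_{j\ne i}v'(x_i-x_j)$ is therefore at least
$$\int\Big(\big(1-(1-\vartheta)\1_{\Omega_i}\big)|\nabla u|^2+\Vext|u|^2+\frac{g\1_{\Omega_i}}{N|B|}|u|^2\Big).$$

Let $\iota_r$ be the uniform probability density on $B(0,r)$, and let $\chi=\iota_\ell*\iota_\ell*\iota_{\ell'}*\iota_{\ell'}$ with $\ell'=N^{-1/4}$. The last potential above is $O(N^{1/5})$. Convolving it with $\iota_\ell*\iota_{\ell'}*\iota_{\ell'}$ costs $O(N^{1/5}\ell')\|u\|^2_{H^1}$ and gives $\frac gN\sum_{j\in I_i}\chi(x_i-x_j)$. Since $\chi\ge0$ and $0\le\widehat\chi\le1$,
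$$\frac1N\sum_i\sum_{j\in I_i}\chi(x_i-x_j)\ge\frac1N\sum_{\substack{i,j\in I\\ i\neq j}}\chi(x_i-x_j)\ge2\sum_{i\in I}\chi*\varphi_\infty^2(x_i)-N\int\varphi_\infty^4-\chi(0),$$
and $\chi(0)\lesssim N^{3/4}$. As a function of $x_i$, the difference $\1_{i\in I}\,\chi*\varphi_\infty^2-\varphi_\infty^2$ tends to $0$ in $L^{3/2}$, uniformly in the other variables. Up to the constant $-gN\int\varphi_\infty^4-o(N)$, we are left with the sum over $i$ of the forms
$$\int\Big(\big(1-(1-\vartheta)\1_{\Omega_i}\big)|\nabla u|^2+(\Vext+2g\varphi_\infty^2)|u|^2\Big)-o(1)\|u\|^2_{H^1}.$$

A normalized sequence $u_N$ on which these forms stay bounded has a subsequence converging to some $u$, weakly in $H^1$ and strongly in $L^2$. Moreover $\1_{\Omega_i^c}\nabla u_N\rightharpoonup\nabla u$, since $|\Omega_i|\to0$. By lower semicontinuity, the gap of $D_\infty$ and $\varphi\to\varphi_\infty$, each form is at least
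$$\big(\mu_\infty-(8\pi\ao-2g)\|\varphi_\infty\|_\infty^2-o(1)\big)\|u\|^2+d_\infty\|Qu\|^2,$$
uniformly in the other variables. Sum over $i$, and choose $m'$ large and $\vartheta$ small.
\end{proof}

\section{The quadratic transform}\label{sec:quad}

In this section $\Phi$ is admissible. Let $a_x$ be the annihilation operators on the bosonic Fock space $\cF_+$ over $\gH_+$, and let $\cN$ be the number operator. We diagonalize
$$\mathbb H=\dd\Gamma(D+K)+\frac12\iint K(x,y)(a_x^*a_y^*+a_xa_y)\,\dd x\dd y$$
by means of the real operators of \cite{GS},
$$c=\tfrac12(D^{1/2}E^{-1/2}+D^{-1/2}E^{1/2}),\qquad s=\tfrac12(D^{1/2}E^{-1/2}-D^{-1/2}E^{1/2}).$$
We view them as maps from $\gH_+$ to $L^2(\R^3)$, and put $\gamma=ss^*$ and $\alpha=cs^*=sc^*$. Note that $cc^*=Q+\gamma$.

\subsection{Properties of $c$ and $s$}

\begin{lemma}\label{lem:cs}
For $p\in\{0,\pm\frac12\}$, the operators $D^pcE^{-p}$ and $D^psE^{-p}$ are uniformly bounded. Moreover,
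\begin{gather}
Dc-cE=Ds+sE=-K(c+s),\label{eq:BdG}\\
\|s\|_{\HS}+\|s\|_{2\to\infty}+\|cE^{-1}\|_{2\to\infty}\lesssim1,\label{eq:s1}\\
\|D^{1/2}s\|_{\HS}^2+\|sE^{1/2}\|_{\HS}^2\lesssim N,\qquad\|s\min\{E,N\}^{1/2}\|_{\HS}^2\lesssim\sqrt N.\label{eq:s2}
\end{gather}
\end{lemma}

\begin{proof}
The first statement follows from $E^2\simeq D^2$ and its consequence $E\simeq D$. Take eigenbases $Du_i=d_iu_i$ and $Ew_l=\tilde e_lw_l$ of $\gH_+$. Then \eqref{eq:BdG} is the identity
$$(d_i-\tilde e_l)\la u_i,cw_l\ra=(d_i+\tilde e_l)\la u_i,sw_l\ra=\frac{d_i^2-\tilde e_l^2}{2\sqrt{d_i\tilde e_l}}\la u_i,w_l\ra=-\la u_i,K(c+s)w_l\ra .$$
It shows that $DcE^{-1}$ is bounded and that $s=-\int_0^\infty e^{-tD}K(c+s)e^{-tE}\dd t$. The two $L^\infty$ bounds follow from \eqref{eq:heat}.

For $d,e>0$ we have
$$\frac1{(d+e)^2}\le\frac1{d^2},\qquad\frac{d+e}{(d+e)^2}\le\frac1d,\qquad\frac{\min\{e,N\}}{(d+e)^2}\le\frac{2N}{d(d+N)}.$$
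The three Hilbert--Schmidt bounds thus reduce to estimates of $\|g(D)K\|_{\HS}$, where $g(d)^2$ is the corresponding right side. The first and third follow from \eqref{eq:heat} and
$$\|g(D)K\|_{\HS}\lesssim\|\varphi\, g(D)Q\|_{\HS}\le\|g(D)Q\|_{2\to\infty}.$$
For the second, $QD^{-1}Q\lesssim(1-\Delta)^{-1}$ gives $\|D^{-1/2}K\|^2_{\HS}\lesssim\int\Phi W\lesssim N$.
\end{proof}

For a real operator $T$ we write $Ta\xi=\sum_lTw_l\otimes a(w_l)\xi\in L^2(\R^3)\otimes\cF_+$, where $(w_l)$ is any real orthonormal basis of $\gH_+$. We define $Ta^*\xi$ in the same way. The commutation relations give
\begin{equation}\label{eq:CCR}
\|Ta^*\xi\|^2=\|Ta\xi\|^2+\|T\|^2_{\HS}\|\xi\|^2.
\end{equation}
Set $b=c^*a-s^*a^*$, so that $a=cb+sb^*$. Since $s$ is Hilbert--Schmidt, this Bogoliubov transformation is unitarily implemented, and $\cF_+$ is also a Fock space for the operators $b$. Define
$$A=\dd\Gamma_b(E)+1,\qquad\cM=\dd\Gamma_b(1)+1.$$
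These operators commute, and $\cM\lesssim A$. The identities $cEc^*+sEs^*=D+K$ and $cEs^*+sEc^*=-K$ give the standard diagonalization (see \cite{GS,NNS})
\begin{equation}\label{eq:diag}
\mathbb H=A-1+e_{\rm B}(\Phi),\qquad e_{\rm B}(\Phi)=-\tr(sEs^*).
\end{equation}

\begin{lemma}\label{lem:weights}
For $0\le p\le4$,
\begin{equation}\label{eq:equiv}
\cM^p\simeq(\cN+1)^p,\qquad\cM^p(A+N)\simeq(\cN+1)^p(\dd\Gamma(D)+N).
\end{equation}
If $\xi=\1(\cN\le L)\xi$ with $L\ge1$, and $0\le p\le p'\le4$, then
\begin{equation}\label{eq:trunc}
\la\cM^{p'}\ra_\xi\lesssim L^{p'-p}\la\cM^p\ra_\xi,\qquad\la\cM^{p'}A\ra_\xi\lesssim L^{p'-p}\la\cM^pA\ra_\xi .
\end{equation}
\end{lemma}

\begin{proof}
If $(\cN+1)^p\lesssim\cM^p$, then \eqref{eq:CCR} gives
$$\la(\cN+1)^{p+1}\ra_\xi\lesssim\|\xi\|^2+\|\cM^{p/2}(cb+sb^*)\xi\|^2\lesssim\la\cM^{p+1}\ra_\xi .$$
Induction, the symmetry between $a$ and $b$, and operator monotonicity prove the first equivalence. For the second, apply the first to $D^{1/2}(cb+sb^*)\xi$ and to $E^{1/2}(c^*a-s^*a^*)\xi$, and use \eqref{eq:CCR} and Lemma \ref{lem:cs}. Finally, $\la\cM^p(A-1)\ra_\xi=\|(\cM+1)^{p/2}E^{1/2}b\xi\|^2$, and $b\xi$ lies in the sectors $\cN\le L+1$. So \eqref{eq:trunc} follows from the first equivalence.
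\end{proof}

\subsection{Two-body estimates}
On functions of $(x,y)$, the symbols $\Phi$ and $W$ denote multiplication by $\Phi(x-y)$ and $W(x-y)$. Let $L^2_\Phi$ be the space with norm
$$\|\psi\|_\Phi^2=\iint\Phi(x-y)\|\psi(x,y)\|^2\dd x\dd y,$$
where $\psi$ may take values in $\cF_+$. Put
$$\psi_0=\varphi\otimes\varphi,\qquad\cJ u=\varphi\otimes u+u\otimes\varphi,\qquad\bc=c\otimes c,\qquad R_z=(h_1+h_2+z)^{-1}.$$
Clearly $\|\cJ u\|_\Phi\lesssim\|u\|$.

We call an operator \emph{regular} if it is uniformly bounded from $L^2$ to $L^2_\Phi$. If $\|T\|_{2\to\infty}\lesssim1$, then $T\otimes1$ and $1\otimes T$ are regular. By \eqref{eq:heat}, $R_z$ is regular, uniformly for $z\ge1$. If $T$ and $T'$ are regular, then $TT'^*\Phi$ is uniformly bounded on $L^2_\Phi$.

\begin{lemma}\label{lem:two}
Let $z\ge1$, $\kappa>0$ and $w(x)=\kappa+x/\kappa$. The operator $T_z=W-R_z\Phi$ on $L^2_\Phi$ satisfies
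\begin{equation}\label{eq:Tz}
0\le T_z\le N,\qquad\la\cJ u,T_z\cJ u\ra_\Phi\lesssim\la u,w(h+z)u\ra .
\end{equation}
The operator $\big(\bc(E_1+E_2+z)^{-1}\bc^*-R_z\big)\Phi$ is uniformly bounded on $L_\Phi^2$. Moreover,
\begin{equation}\label{eq:trace}
\|\bc F\|_\Phi\lesssim\|w(E_1)^{1/2}E_2^{1/2}F\|,\qquad\|\bc F\|_\Phi\lesssim\|E_1F\|.
\end{equation}
All constants are independent of $z$ and $\kappa$.
\end{lemma}

\begin{proof}
Clearly $T_z\le W\le N$. With $r=x-y$ we have $R_z\le(1-2\Delta_r)^{-1}$, and the kernel of this operator lies between $0$ and $(8\pi|r-r'|)^{-1}$. The Cauchy--Schwarz inequality gives $\la\Phi\psi,R_z\Phi\psi\ra\le\la\psi,W\psi\ra_\Phi$, that is, $T_z\ge0$.

Let $G=\frac12(\kappa^2-\Delta)^{-1}\Phi$. Then $0\le W-G\lesssim\kappa$, $\|G\|_2^2\lesssim\kappa^{-1}$ and $-2\Delta G\le\Phi$. We use
\begin{gather*}
\la\Phi\psi,R_z\Phi\psi\ra\ge2\la\Phi\psi,G\psi\ra-\la G\psi,(h_1+h_2+z)G\psi\ra,\\
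\iint|\nabla(G\psi)|^2=\iint\big(G^2|\nabla\psi|^2+G(-2\Delta G)|\psi|^2\big).
\end{gather*}
Together they give
$$\la\psi,T_z\psi\ra_\Phi\le\la\psi,(W-G)\psi\ra_\Phi+\iint G^2\Big(|\nabla\psi|^2+(\Vext(x)+\Vext(y)+z)|\psi|^2\Big).$$
Take $\psi=\cJ u$. For fixed $x-y$, the integral of the last bracket over $y$ is $O(\la h+z\ra_u)$, by \eqref{eq:cacc} applied to translates of $u$. This proves \eqref{eq:Tz}.

By \eqref{eq:BdG}, the operator $\Theta=(h_1+h_2)\bc-\bc(E_1+E_2)$ is bounded. Hence
$$\bc(E_1+E_2+z)^{-1}=R_z\bc+R_z\Theta(E_1+E_2+z)^{-1}$$
is regular. Since $cc^*-1=\gamma-|\varphi\ra\la\varphi|$ maps $L^2$ to $L^\infty$, the operator $\bc\bc^*-1$ is regular too. The second claim now follows from
$$\bc(E_1+E_2+z)^{-1}\bc^*-R_z=R_z(\bc\bc^*-1)+R_z\Theta(E_1+E_2+z)^{-1}\bc^* .$$

The Cauchy--Schwarz inequality in Fourier space, at fixed total momentum $P$, gives
$$\sup_r\int|\psi(y+r,y)|^2\dd y\lesssim\Big(\sup_P\int\frac{\dd q}{w(q^2)|P-q|^2}\Big)\|w(-\Delta_x)^{1/2}\nabla_y\psi\|^2.$$
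By rearrangement the supremum is attained at $P=0$, where the integral is finite and independent of $\kappa$. Since $c^*(-\Delta)c\lesssim E$, the first bound in \eqref{eq:trace} follows. The second follows from \eqref{eq:s1}.
\end{proof}

\subsection{The pair function and the constant term}
We identify $\alpha$ with its kernel and subtract the short-range singularities:
$$\beta=\alpha+W\psi_0,\qquad e(\Phi)=e_{\rm B}(\Phi)+\tfrac12\la\psi_0,W\psi_0\ra_\Phi .$$

\begin{lemma}\label{lem:beta}
We have $\|\beta\|_\Phi^2\lesssim\sqrt N$ and $|\la\beta,\cJ u\ra_\Phi|\lesssim\|u\|_h$. Moreover, $|e(\Phi_0)|\lesssim1$ and $|e(\Phi_1)-e(\Phi_0)|\lesssim N^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:BdG}, $D\alpha+\alpha D=-K-K(\alpha+\gamma)-(\alpha+\gamma)K$. With the regular operator $R=(D_1+D_2+2)^{-1}$, this gives
\begin{equation}\label{eq:alpha}
\alpha=-R\Phi\psi_0+RF_\Phi,\qquad\|F_\Phi\|\lesssim1.
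\end{equation}
By the resolvent identity, $\|\beta-T_1\psi_0\|_\Phi\lesssim1$. Since $T_1\ge0$ and $\psi_0=\frac12\cJ\varphi$, the bound on $\la\beta,\cJ u\ra_\Phi$ follows from Cauchy--Schwarz and \eqref{eq:Tz}.

Let $G=\frac12(1-\Delta)^{-1}\Phi$ and $\varrho=2\nabla G(x-y)\cdot(\nabla_x-\nabla_y)\psi_0$. Because $D\varphi=0$,
\begin{equation}\label{eq:rho}
R\Phi\psi_0=G\psi_0+R\varrho,\qquad\|\varrho\|\lesssim\|\nabla G\|_2,\qquad\|R^{1/2}\varrho\|\lesssim\|G\|_2.
\end{equation}
For the last bound, test $\nabla G(x-y)\cdot\nabla\varphi(x)\varphi(y)$ against a function in $H^1(\R^6)$, integrate by parts in $y$, and use \eqref{eq:cacc}. The other term is symmetric. Note that \eqref{eq:rho} also holds for differences of admissible functions.

We have $\|G\|_2\lesssim1$ and $\|\nabla G\|_2^2\le\int\Phi W\lesssim N$. So \eqref{eq:heat} with $z=N$ yields
$$\|R\varrho\|_\Phi^2\lesssim N^{-1/2}\big(\|\varrho\|^2+N\|R^{1/2}\varrho\|^2\big)\lesssim\sqrt N.$$
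This bounds $\beta=(W-G)\psi_0-R\varrho+RF_\Phi$.

Now let $\Phi$ run through a segment of admissible functions with increment $\Phi'$. Denote the increments of $K$ and $G$ by $K'$ and $G'$. The ground state energy $e_{\rm B}$ is concave along the segment, and its derivative is $\tr(K'\gamma)+\la\Phi'\psi_0,\alpha\ra$ almost everywhere. Put
$$I(\Phi)=\la\psi_0,W\psi_0\ra_\Phi-\la\Phi\psi_0,R\Phi\psi_0\ra .$$
By \eqref{eq:alpha} and \eqref{eq:rho}, the derivative of $e-\frac12I$ is $\tr(K'\gamma)+O(\|G'\|_2)$.

Let $M(r)=\int\varphi^2(y+r)\varphi^2(y)\dd y$, which is bounded together with its first two derivatives. From \eqref{eq:rho} we obtain
\begin{equation}\label{eq:I}
I(\Phi)=\iint\Phi(r)\Phi(r')M(r)\frac{1-e^{-|r-r'|}}{8\pi|r-r'|}\dd r\dd r'+\int G^2\Delta M-\|R^{1/2}\varrho\|^2 .
\end{equation}
On the segment from $0$ to $\Phi_0$ all these quantities are $O(1)$, so $|e(\Phi_0)|\lesssim1$.

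On the segment from $\Phi_0$ to $\Phi_1$ we have $|\tr(K'\gamma)|\lesssim N^{-1}$ by \eqref{eq:01} and \eqref{eq:s2}. By \eqref{eq:path}, $\|G'\|_2\le k^{-2}\|\Phi_1\|_2\lesssim N^{-1/2}$. Hence $e-\frac12I$ and the last two terms of \eqref{eq:I} change by $O(N^{-1/2})$. The first term of \eqref{eq:I} changes by $O(k^{-1})$, because its kernel is Lipschitz.
\end{proof}

For $t\in\{0,1\}$ define $\cE_t=N\mu-\frac{N+1}2\int\varphi^2(\Phi_t*\varphi^2)+e(\Phi_t)$. By Lemmas \ref{lem:one} and \ref{lem:beta},
\begin{equation}\label{eq:E0}
\cE_0=N\cE_{\rm H}(\varphi)+O(1)\le Ne_{\rm GP}+C,\qquad|\cE_1-\cE_0|\lesssim N^{-1/2}.
\end{equation}

\section{The excitation Hamiltonian}\label{sec:exc}

\subsection{An exact decomposition}
Let $t\in\{0,1\}$, and drop the index from $\Phi_t,W_t,f_t,v_t$. The excitation map $U$ of \cite{LNSS} sends $\sum_n\varphi^{\otimes(N-n)}\otimes_s\xi_n$ to $(\xi_n)_{n\le N}$. It is unitary onto $\cF_+^{\le N}=\1(\cN\le N)\cF_+$, and it turns the annihilation of a condensate particle into $\sqrt{n_0}$, where $n_0=(N-\cN)_+$. Define
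$$\cH_t=U\Big(\sum_i(D+\mu-\Phi*\varphi^2)_i+\sum_{i<j}v(x_i-x_j)\Big)U^*.$$
Thus $\cH_0=UH_N[v_0]U^*$.

The interaction energy of $\xi\in\cF_+^{\le N}$ is $\frac12\iint v(x-y)\|(\Xi\xi)(x,y)\|^2$. Here $\Xi=aa+\pi$, with $(aa\xi)(x,y)=a_xa_y\xi$ and
$$\pi\xi=\psi_0\sqrt{n_0(n_0-1)}\,\xi+\cJ a\sqrt{n_0}\,\xi .$$
We write this as
$$\pi\xi=N\psi_0\xi+\sqrt N\cJ Z\xi,\qquad Z\xi=a\sqrt{\frac{n_0}N}\,\xi+\varphi\otimes\frac{\sqrt{n_0(n_0-1)}-N}{2\sqrt N}\,\xi .$$
These definitions make sense on all of $\cF_+$. In the sectors of $\cN$, the two coefficients in $Z$ are bounded by $1$ and by $\min\{\cN+1,N\}/\sqrt N$. So Lemma \ref{lem:weights} gives, for $0\le p\le3$,
\begin{equation}\label{eq:Z}
\begin{gathered}
\la\cM^p\ra_{Z\xi}\lesssim\la\cM^{p+1}\ra_\xi,\qquad\|(Z-a)\xi\|^2\lesssim N^{-1}\la\cM^2\ra_\xi,\\
\la\cM^p(N+h+A)\ra_{Z\xi}\lesssim\la\cM^{p+1}(N+A)\ra_\xi .
\end{gathered}
\end{equation}
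On $L^2(\R^3)\otimes\cF_+$, the operator $h$ acts on the first factor, and $A$ and $\cM$ act on the second.

Normal ordering in the operators $b$ gives $aa=\alpha+Y+S$, where
$$Y_{xy}=(cb)_x(cb)_y,\qquad S_{xy}=(sb^*)_x(cb)_y+(sb^*)_y(cb)_x+(sb^*)_x(sb^*)_y .$$
From \eqref{eq:trace} with $\kappa=1$, and from \eqref{eq:s1}, we get
\begin{equation}\label{eq:YS}
\|Y\xi\|_\Phi\lesssim\|A\xi\|,\qquad\|\cM^pS\xi\|_\Phi\lesssim\|\cM^{p+1}\xi\|\quad(|p|\le1).
\end{equation}
The function $u(y)=\la\xi,a_y\xi\ra$ satisfies $\|u\|_h\lesssim\|\xi\|\|A^{1/2}\xi\|$, by the first statement of Lemma \ref{lem:cs}. Lemma \ref{lem:beta} then yields
\begin{equation}\label{eq:lin}
|\la\beta\xi,\cJ a\xi\ra_\Phi|\lesssim\la A\ra_\xi .
\end{equation}

\begin{lemma}\label{lem:exc}
For $\xi$ in the form domain of $A$, define
\begin{align*}
\cL(\xi)&=\la A\ra_\xi+\frac1{\sqrt N}\re\la(Y+S+\beta)\xi,\cJ Z\xi\ra_\Phi+\frac1{2N}\la\cJ Z\xi,W\cJ Z\xi\ra_\Phi,\\
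\cV(\xi)&=\frac12\iint v(x-y)\,\|(aa\xi+N^{-1}W\pi\xi)(x,y)\|^2\ge0,\\
\cR(\xi)&=-2\re\la(\cN+1)\xi,a(u_*)\xi\ra,\qquad u_*=Q(\Phi*\varphi^2)\varphi .
\end{align*}
Let $\xi_\le=\1(\cN\le N)\xi$. Then
\begin{equation}\label{eq:exc}
\la\cH_t-\cE_t+1\ra_{\xi_\le}\le\cL(\xi)+\cV(\xi)+N^{-1/2}\cR(\xi)+O\big(N^{-1}\la\cM^2\ra_\xi\big),
\end{equation}
with equality if $\xi\in\cF_+^{\le N}$.
\end{lemma}

\begin{proof}
First let $\xi\in\cF_+^{\le N}$. Write $\Xi=(aa+N^{-1}W\pi)+f\pi$ and use $vf=\Phi/N$. The interaction energy becomes
$$\cV(\xi)+\frac1N\re\la aa\xi,\pi\xi\ra_\Phi+\frac1{2N^2}\la\pi\xi,W\pi\xi\ra_\Phi+\frac1{2N}\|\pi\xi\|^2_\Phi .$$
Put $\mu_*=\int\varphi^2(\Phi*\varphi^2)$. Expanding the last term and adding the one-body part of $\cH_t$, we obtain
\begin{align*}
&\Big(N\mu-\frac{N+1}2\mu_*\Big)\|\xi\|^2+\la\dd\Gamma(D+K)\ra_\xi-\frac2N\re\la\sqrt{n_0}(\cN+1)\xi,a(u_*)\xi\ra\\
&\qquad+\frac1N\Big\la\frac{\mu_*}2\cN(\cN+1)-\cN\dd\Gamma\big(Q(\Phi*\varphi^2)Q+K\big)\Big\ra_\xi .
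\end{align*}
The second line is an error term. Since $|\sqrt{n_0}-\sqrt N|\le\sqrt\cN$, the last term in the first line equals $N^{-1/2}\cR(\xi)$ up to the stated error. Next, inserting $\pi\xi=N\psi_0\xi+\sqrt N\cJ Z\xi$ and \eqref{eq:diag} gives
\begin{equation}\label{eq:L}
\la\dd\Gamma(D+K)\ra_\xi+\frac1N\re\la aa\xi,\pi\xi\ra_\Phi+\frac1{2N^2}\la\pi\xi,W\pi\xi\ra_\Phi=\cL(\xi)+(e(\Phi)-1)\|\xi\|^2 .
\end{equation}
This proves the equality.

The identity \eqref{eq:L} holds for general $\xi$ as well. The vectors $\pi\xi=\pi\xi_\le$ and $aa\xi_\le$ lie in the sectors $\cN\le N-2$, while $aa(\xi-\xi_\le)$ is orthogonal to these sectors. Since $D+K\ge0$, replacing $\xi_\le$ by $\xi$ can only increase $\cV$ and the left side of \eqref{eq:L}. It does not change the term containing $\sqrt{n_0}(\cN+1)$. Finally, $\|\xi-\xi_\le\|^2\lesssim N^{-2}\la\cM^2\ra_\xi$ and $|e(\Phi)|\lesssim1$.
\end{proof}

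\subsection{The cubic term}
The term of $\cL$ containing $Y$ is not small. Its second-order effect cancels the last term of $\cL$. This cancellation is measured by
$$\cT=W-\tfrac12YA^{-1}Y^*,$$
which acts on the functions in $L^2_\Phi\otimes\cF_+$ that are symmetric in $(x,y)$. Here $Y^*$ is the adjoint with respect to $\la\cdot,\cdot\ra_\Phi$. Note that $\cT$ commutes with $\cM$.

\begin{lemma}\label{lem:cubic}
Let $\kappa>0$ and $B_\kappa=\kappa\cM+\kappa^{-1}(h+A)$. For $\zeta\in L^2(\R^3)\otimes\cF_+$,
$$|\la\cJ\zeta,\cT\cJ\zeta\ra_\Phi|\lesssim\la B_\kappa\ra_\zeta,\qquad\|\cT\cJ\zeta\|_\Phi^2\lesssim N\la B_\kappa\ra_\zeta+\|A\zeta\|^2,$$
with constants independent of $\kappa$.
\end{lemma}

\begin{proof}
We work in the sector $\cM=n+1$. Label the variables $x,y$ by $1,2$ and the quasi-particles by $3,\dots,n+2$. Let $\psi=\cJ\zeta$, let $\psi'$ be symmetric in $(x,y)$, and put $F=\bc^*\Phi\psi$ and $F'=\bc^*\Phi\psi'$. Then $Y^*\psi$ is $\sqrt{(n+1)(n+2)}$ times the symmetrization of $F$. Hence
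\begin{equation}\label{eq:exch}
\tfrac12\la\psi',YA^{-1}Y^*\psi\ra_\Phi=\Big\la F',\widehat A^{-1}\Big(1+2n\Pi_1+\frac{n(n-1)}2\Pi_2\Big)F\Big\ra,
\end{equation}
where $\widehat A=1+\sum_{i=1}^{n+2}E_i$, and $\Pi_1,\Pi_2$ are the permutations $(13)$ and $(13)(24)$.

\emph{The direct term.} Apply Lemma \ref{lem:two} with $z$ in the spectrum of $A$. It shows that $W$ minus the first term of \eqref{eq:exch} is $T_z+O(1)$. Since $T_z^2\le NT_z$ and $B_\kappa\ge2$, this part satisfies both bounds by \eqref{eq:Tz}.

\emph{Exchange terms, first bound.} If $\Pi$ is a unitary involution and $L>0$ satisfies $\Pi L\Pi=L^{-1}$, then $\pm\Pi\le L$. With $w_i=w(E_i)$ we get $\pm\Pi_1\le w_3/w_1$ and $\pm\Pi_2\le w_3E_4/(w_1E_2)$. All these operators commute with $\widehat A$. By the symmetry of $F$ in the last $n$ variables, both exchange terms with $F'=F$ are bounded by a constant times
$$\Big\la F,w_1^{-1}E_2^{-1}\sum_{i\ge3}w_i\,F\Big\ra\lesssim\Big\la\psi,\sum_{i\ge3}w_i\,\psi\Big\ra_\Phi\lesssim\la B_\kappa\ra_\zeta .$$
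The first step is the dual of \eqref{eq:trace}.

\emph{Exchange terms, second bound.} Write $F=(E_1E_2)^{1/2}G$ and $F'=(E_1E_2)^{1/2}G'=E_1G''$. By the duals of \eqref{eq:trace}, we have $\|G'\|+\|G''\|\lesssim\|\psi'\|_\Phi$ and $\|AG\|\lesssim\|A\zeta\|$, where $A$ acts on the last $n$ variables. Moving the weights through the permutations gives
\begin{align*}
n|\la F',\widehat A^{-1}\Pi_1F\ra|&\le n\,\|\widehat A^{-1}(E_2E_3)^{1/2}G''\|\,\|E_3G\|\le\|G''\|\|AG\|,\\
n(n-1)|\la F',\widehat A^{-1}\Pi_2F\ra|&\le n(n-1)\|\widehat A^{-1}(E_3E_4)^{1/2}G'\|\,\|(E_3E_4)^{1/2}G\|\le\|G'\|\|AG\|.
\end{align*}
Taking the supremum over normalized $\psi'$ completes the proof.
\end{proof}

\section{Comparison of potentials with the same scattering length}\label{sec:comp}

\begin{lemma}\label{lem:comp}
Let $\lambda_j(t)=\lambda_j(H_N[v_t])$. If $\lambda_j(1)\le C_1N$, then for large $N$
$$\lambda_j(0)\le\lambda_j(1)+C\,\frac{\log N}N\Big(1+\big(\lambda_j(1)-\lambda_1(0)\big)_+\Big).$$
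The constant $C$ and the threshold for $N$ may depend on $C_1$, but not on $j$.
\end{lemma}

\begin{proof}
We omit the index $t$ and denote $\partial_t$ by a dot. Since $\int(2|\nabla f|^2+vf^2)=\int vf\lesssim N^{-1}$, Sobolev's inequality gives
\begin{equation}\label{eq:core}
|\{f<1/2\}|\lesssim N^{-3}.
\end{equation}

\emph{Step 1: adding a particle.} Let $\mathsf E_n$ be the ground state energy of $n\le N$ particles with interaction $v$. It is also the lowest energy without symmetry constraint. We claim that $\mathsf E_n\le\mathsf E_{n-1}+C$.

Fix a normalized $u_0\in C_c^\infty$ and put $J=\min\{1,2\min_{i<n}f(x_n-x_i)\}$. As a trial state take $u_0(x_n)J\Psi$, where $\Psi$ is the ground state of $n-1$ particles. By \eqref{eq:core}, its squared norm is $1-O(N^{-2})$. Its energy above $\mathsf E_{n-1}$ is
$$\int\Big(|\nabla(u_0J)|^2+\Big(\Vext(x_n)+\sum_{i<n}v(x_n-x_i)\Big)|u_0J|^2\Big)|\Psi|^2\lesssim1+n\int(2|\nabla f|^2+vf^2)\lesssim1,$$
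where the gradient is taken in all variables and we integrated over $x_n$ first. This proves the claim.

\emph{Step 2: the pair density.} Let $\Psi$ be a normalized eigenfunction of $H_N[v]$ with eigenvalue $\lambda\le2C_1N$. Let $\rho\in W^{1,1}(\R^3)$ be the probability density of $r=x_1-x_2$, and put $\kappa=1+\lambda-\mathsf E_{N-2}$. Then $1\le\kappa\lesssim N$.

Test the eigenvalue equation with $\chi(r)\Psi$, where $\chi\ge0$ is bounded and Lipschitz. The Hamiltonian of the particles $3,\dots,N$ is at least $\mathsf E_{N-2}$. Dropping nonnegative terms, we find
$$\kappa\int\chi\rho\ge\int\chi\big(2|\nabla_r\Psi|^2+v(r)|\Psi|^2\big)+\int\nabla\chi\cdot\nabla\rho .$$
Since $2\Delta f=vf$, the first integral on the right equals
$$2\int\chi f^2|\nabla_r(\Psi/f)|^2-2\int\rho\,\nabla\chi\cdot\nabla f/f .$$
Hence $\int f^2\nabla\chi\cdot\nabla(\rho/f^2)\le\kappa\int\chi\rho$. Take $\chi=g/f$, where $g\ge0$ and $g,\nabla g,\Delta g$ are bounded. With $u=\rho/f\in L^1$, integration by parts gives
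\begin{equation}\label{eq:sub}
\int u\,\big(-\Delta+\tfrac12v\big)g\le\kappa\int ug .
\end{equation}
In particular $-\Delta u\le\kappa u$, so that $u\le e\cdot e^{\Delta/\kappa}u$. Together with \eqref{eq:core}, this yields
$$\|u\|_\infty\lesssim\kappa^{3/2}\|u\|_1\lesssim N^{3/2}\big(1+N^{-3}\|u\|_\infty\big).$$
Therefore $\|u\|_\infty\lesssim N^{3/2}$.

\emph{Step 3: differentiating the eigenvalue.} The family $v_t$ is analytic in $L^\infty$. So $\lambda_j(t)$ is Lipschitz, and for almost every $t$ we have $\dot\lambda_j=\binom N2\int\dot v\rho$ for some eigenfunction. Differentiating $vf=2\Delta f$ gives $\dot v=f^{-1}(2\Delta-v)\dot f$. Since $\dot f\ge0$, we may take $g=\dot f$ in \eqref{eq:sub}. This gives
$$\dot\lambda_j\ge-2\kappa\binom N2\int u\dot f .$$
By \eqref{eq:path}, $\int\dot f\lesssim N^{-3}$ and $v\rho=N^{-1}\Phi_tu\ge2k^2t\,u\dot f$. Also $\binom N2\int v\rho\le\lambda_j$. As long as $\lambda_j(t)\le2C_1N$, we therefore have
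\begin{equation}\label{eq:ode}
\dot\lambda_j\ge-\kappa\,\epsilon(t),\qquad\epsilon(t)=\frac CN\min\{t^{-1},N^{3/2}\},\qquad\int_0^1\epsilon\lesssim\frac{\log N}N .
\end{equation}

Integrating down from $t=1$ with $\kappa\lesssim N$ gives $\lambda_j(t)\le\lambda_j(1)+C\log N$. By continuity, \eqref{eq:ode} therefore holds on all of $[0,1]$. It also holds for the ground state, where $\kappa\le C$ by Step 1. Thus $\lambda_1(t)\ge\lambda_1(0)-1$. Using Step 1 again, we get $\kappa\le y(t):=\lambda_j(t)-\lambda_1(0)+C$. So $\dot y\ge-\epsilon y$, and Gr\"onwall's lemma completes the proof.
\end{proof}

\section{Excitation spectrum}\label{sec:spec}

\subsection{The lower bound}

\begin{lemma}\label{lem:low}
Let $\Phi=\Phi_0$. There is $\delta_1>0$ such that for every $j$, with $\Lambda=\min\{\lambda_j(A),\delta_1N\}$,
$$\lambda_j(H_N[v_0])-\cE_0+1\ge\Lambda-C\Lambda^{3/2}N^{-1/2}\ge\Lambda/2 .$$
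\end{lemma}

\begin{proof}
We use a small parameter $\delta>0$, fixed in Step 2. Only constants written $C_\delta$ depend on it.

\emph{Step 1: localization.} Choose functions with $\theta^2+\bar\theta^2=1$ and Lipschitz constants $C/(\delta N)$, such that $\theta=1$ on $[0,\delta N/2]$ and $\theta=0$ on $[\delta N,\infty)$. For $\xi\in\cF_+^{\le N}$ let
$$\xin=\theta(\cN)\xi,\qquad\xout=\bar\theta(\cN)\xi,\qquad\xi_>=\1(\cN\ge\delta N/4)\xi .$$
The part of $U\sum_ih_iU^*$ that does not commute with $\cN$ is $\sqrt{n_0}\,a(Qh\varphi)+{\rm h.c.}$ It has norm $O(N)$, so its IMS localization error is at most $C_\delta/N$.

For the interaction we use the pointwise identity
$$\|\Xi\xi\|^2=\|\theta(\cN+2)\Xi\xi\|^2+\|\bar\theta(\cN+2)\Xi\xi\|^2=\|\Xi\xin+r\|^2+\|\Xi\xout+\bar r\|^2 .$$
Here $r=\theta(\cN+2)\pi\xi-\pi\xin$, and $\bar r$ is defined likewise. The term $aa$ leaves no remainder. Both remainders lie in the sectors $\cN\ge\delta N/3$, and
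$$\sup_x\int\big(\|r(x+y,y)\|^2+\|\bar r(x+y,y)\|^2\big)\dd y\le C_\delta\|\xi_>\|^2 .$$
The part of $\pi\xin$ in these sectors obeys the same bound with $CN^2$ in place of $C_\delta$.

Expanding $v\|(\Xi-f\pi)\xin+r\|^2\ge0$ gives
$$v\|\Xi\xin+r\|^2\ge v\|\Xi\xin\|^2-v\|(\Xi-f\pi)\xin\|^2+2vf\re\la r,\pi\xin\ra .$$
The middle term integrates to $-2\cV(\xin)$. Since $\int vf\lesssim N^{-1}$, the integral of the last term is at most $C_\delta\|\xi_>\|^2$ in absolute value.

For the outer part take $v'\le v$ from Lemma \ref{lem:BEC}, with $\eps=d_\infty\delta/8$. Then $\int v'\le C_\delta/N$ and
$$v\|\Xi\xout+\bar r\|^2\ge(1-N^{-1})v'\|\Xi\xout\|^2-Nv'\|\bar r\|^2 .$$
All localization errors are thus bounded by $C_\delta N^{-1}\la\cN+1\ra_\xi\le N^{-1/2}\la\cN+1\ra_\xi$. By Lemmas \ref{lem:BEC} and \ref{lem:exc}, together with \eqref{eq:E0} and \eqref{eq:trunc},
\begin{equation}\label{eq:loc}
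\la\cH_0-\cE_0+1\ra_\xi\ge\cL(\xin)-CN^{-1/2}\la\cM^{3/2}\ra_{\xin}+\tfrac14d_\infty\delta N\|\xout\|^2 .
\end{equation}

\emph{Step 2: completing the square.} Define
$$X=\frac1{2\sqrt N}A^{-1}Y^*\cJ Z,\qquad\eta=(1+X)\xin,\qquad\psi=\cJ Z\xin .$$
Then
\begin{equation}\label{eq:square}
\cL(\xin)=\la A\ra_\eta+\frac1{2N}\la\psi,\cT\psi\ra_\Phi+\frac1{\sqrt N}\re\la(S+\beta)\xin,\psi\ra_\Phi .
\end{equation}
Apply Lemma \ref{lem:cubic} in each sector of $\cM$, with $\kappa=(N/\cM)^{1/2}$. By \eqref{eq:Z} and \eqref{eq:trunc} we get, for $0\le p\le2$,
\begin{equation}\label{eq:Terr}
N^{-1}|\la\psi,\cM^p\cT\psi\ra_\Phi|\lesssim N^{-3/2}\la\cM^{p+3/2}(N+A)\ra_{\xin}\lesssim N^{-1/2}\la\cM^{p+1/2}A\ra_{\xin}.
\end{equation}
By \eqref{eq:YS} with $p=-1/4$, we have $|\la S\xin,\psi\ra_\Phi|\lesssim\la\cM^{3/2}\ra_{\xin}$. By \eqref{eq:lin}, \eqref{eq:Z}, \eqref{eq:trunc} and Lemma \ref{lem:beta},
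$$|\la\beta\xin,\psi\ra_\Phi|\lesssim\la A\ra_{\xin}+N^{-1/4}\|\xin\|\|\cM\xin\|\lesssim\la\cM^{1/2}A\ra_{\xin}.$$
So the first two terms on the right side of \eqref{eq:loc} add up to at least $\la A\ra_\eta-CN^{-1/2}\la\cM^{1/2}A\ra_{\xin}$.

We now express this error in terms of $\eta$. By \eqref{eq:YS}, the operator $A^{-1}Y^*$ is bounded. Also $\frac12YA^{-1}Y^*=W-\cT$ and $W\le N$. Using \eqref{eq:Terr} and \eqref{eq:trunc}, we find
\begin{align}
\la\cM^p\ra_{X\xin}&\lesssim N^{-1}\la\cM^{p+1}\ra_{\xin}\lesssim\delta\la\cM^p\ra_{\xin}&&(0\le p\le3),\label{eq:X}\\
\la\cM^pA\ra_{X\xin}&\lesssim\la\cM^{p+1}\ra_{\xin}+\sqrt\delta\,\la\cM^pA\ra_{\xin}&&(0\le p\le2).\nonumber
\end{align}
For small $\delta$, the first line gives $\la\cM^p\ra_\eta\simeq\la\cM^p\ra_{\xin}$. The second then gives $\la\cM^pA\ra_\eta\simeq\la\cM^pA\ra_{\xin}$. Hence $\la\cM^{3/2}A\ra_\eta\le C_2\delta N\la\cM^{1/2}A\ra_\eta$ by \eqref{eq:trunc}. Using $\cM^{1/2}\le\min\{\cM,L\}^{1/2}+\cM^{3/2}/L$ with $L=2C_2\delta N$, we conclude that
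$$\la\cM^{1/2}A\ra_{\xin}\lesssim\la\min\{A,\delta N\}^{1/2}A\ra_\eta .$$
Thus \eqref{eq:loc} becomes
\begin{equation}\label{eq:low}
\la\cH_0-\cE_0+1\ra_\xi\ge\la F(A)\ra_\eta+\tfrac14d_\infty\delta N\|\xout\|^2,
\end{equation}
where $F(x)=x-CN^{-1/2}\min\{x,\delta N\}^{1/2}x$. We fix $\delta$ so small that also $F'\ge1/2$.

\emph{Step 3: min-max.} The vector $\eta$ depends linearly on $\xi$. So the span of the first $j$ eigenvectors of $\cH_0$ contains a unit vector $\xi$ for which $\eta$ is orthogonal to the first $j-1$ eigenvectors of $A$. Then $\eta=\1(A\ge\Lambda)\eta$, and
$$\la F(A)\ra_\eta\ge F(\Lambda)\|\eta\|^2+\tfrac12\la A-\Lambda\ra_\eta .$$
By \eqref{eq:X},
$$\Lambda\|\xin\|^2\le\Lambda\|\eta\|^2+C\Lambda N^{-1/2}\|\eta\|\|A^{1/2}\eta\|\le\Lambda\|\eta\|^2+C(\Lambda/N)^{1/2}\la A\ra_\eta .$$
If $\delta_1$ is small, these two bounds give $\la F(A)\ra_\eta\ge(\Lambda-C\Lambda^{3/2}N^{-1/2})\|\xin\|^2$. Taking also $\delta_1\le d_\infty\delta/4$, we obtain the lemma from \eqref{eq:low}.
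\end{proof}

\subsection{The upper bound}
Now let $\Phi=\Phi_1$. In view of Theorem \ref{thm:sharp}, we keep track of the form
\begin{equation}\label{eq:C}
\cC(\eta)=\re\la(Y+S)\eta,\cJ a\eta\ra_\Phi+\cR(\eta).
\end{equation}
By \eqref{eq:YS} and \eqref{eq:equiv}, we have $|\cC(\eta)|\lesssim\Lambda^{3/2}\|\eta\|^2$ on the range of $P=\1(A\le\Lambda)$.

\begin{lemma}\label{lem:up}
There is $\delta_2>0$ such that the following holds for $1\le\Lambda\le\delta_2N$. If $\mathfrak V$ is a $j$-dimensional subspace of the range of $P$, then
$$\lambda_j(H_N[v_0])-\cE_0+1\le\max_{\eta\in\mathfrak V,\ \|\eta\|=1}\Big(\la A\ra_\eta+\frac{\cC(\eta)}{\sqrt N}\Big)+C\eps,\qquad\eps:=\frac\Lambda{\sqrt N}+\frac{\Lambda^2}N .$$
\end{lemma}

\begin{proof}
\emph{Step 1: trial states.} For a unit vector $\eta\in\mathfrak V$ define
$$\zeta=\big(cb+s\1(E\le N)b^*\big)\eta,\qquad\psi=\cJ\zeta,\qquad\xi_1=\frac1{2\sqrt N}(1-P)A^{-1}Y^*\psi,\qquad\xi=\eta-\xi_1 .$$
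All these vectors lie in the sectors $\cM\le C\Lambda$, and $\zeta=\1(A\le2N)\zeta$. The state $\eta$ contains no quasi-particle of energy above $N$. The commutation relations and Lemma \ref{lem:cs} therefore give
\begin{gather*}
\|\zeta\|^2\lesssim\Lambda,\qquad\la h\ra_\zeta\lesssim N,\qquad\|a\eta-\zeta\|^2=\|s\1(E>N)\|^2_{\HS}\lesssim N^{-1/2},\\
\la A\ra_\zeta\lesssim\la\cM A\ra_\eta+\|sE^{1/2}\1(E\le N)\|^2_{\HS}\lesssim\Lambda^2+\sqrt N .
\end{gather*}
In particular $\|A\zeta\|^2\lesssim N^2\eps$. Put $\psi'=\cJ(Z\xi-\zeta)$. By \eqref{eq:YS} and \eqref{eq:Z},
\begin{equation}\label{eq:small}
\|\xi_1\|^2\lesssim\Lambda/N,\qquad\|Z\xi-a\eta\|^2\lesssim\Lambda^2/N,\qquad\|\psi'\|^2_\Phi\lesssim\eps .
\end{equation}
Let $\cT_P=W-\frac12Y(1-P)A^{-1}Y^*$. By \eqref{eq:YS}, $\|\cT_P-\cT\|\lesssim\Lambda$. Lemma \ref{lem:cubic} with $\kappa=1+\sqrt N/\Lambda$ then gives
\begin{equation}\label{eq:TP}
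|\la\psi,\cT_P\psi\ra_\Phi|\lesssim N\eps,\qquad\|\cT_P\psi\|^2_\Phi\lesssim N^2\eps .
\end{equation}

\emph{Step 2: their energy.} We have $Y\xi_1=N^{-1/2}(W-\cT_P)\psi$ and $\la\eta,A\xi_1\ra=0$. This leads to the identity
\begin{align*}
\cL(\xi)&=\la A\ra_\eta+N^{-1/2}\re\la Y\eta+(S+\beta)\xi,\cJ Z\xi\ra_\Phi\\
&\quad+\frac1{2N}\Big(\la\psi,\cT_P\psi\ra_\Phi+2\re\la\psi',\cT_P\psi\ra_\Phi+\la\psi',W\psi'\ra_\Phi\Big).
\end{align*}
The second line is $O(\eps)$ by \eqref{eq:small} and \eqref{eq:TP}. In the first line, and in $N^{-1/2}\cR(\xi)$, we replace $Z\xi$ by $a\eta$ and $\xi$ by $\eta$. This costs $O(\eps)$, by \eqref{eq:YS}, \eqref{eq:small} and $\|\beta\|_\Phi\lesssim N^{1/4}$. The remaining term with $\beta$ is $O(\eps)$ by \eqref{eq:lin}.

To bound $\cV$, we use $v_1\le2\Phi/N$. This is the only place where the potential has to be soft. We get
$$\cV(\xi)\le\frac1N\big\|(\beta+S)\xi+Y\eta+N^{-1/2}(\cT_P\psi+W\psi')\big\|^2_\Phi\lesssim\frac{\sqrt N+\Lambda^2+N\eps}N\lesssim\eps .$$
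Lemma \ref{lem:exc} now yields
$$\la\cH_1-\cE_1+1\ra_{\xi_\le}\le\la A\ra_\eta+N^{-1/2}\cC(\eta)+C\eps .$$
Since $\xi_1\perp\eta$, we have $\|\xi_\le\|^2=1+O(\Lambda/N)$. For small $\delta_2$ the linear map $\eta\mapsto\xi_\le$ is therefore injective, and normalizing costs $O(\Lambda^2/N)$. By the min-max principle and \eqref{eq:E0}, the asserted bound holds for $\lambda_j(\cH_1)$.

\emph{Step 3: back to $v_0$.} By \eqref{eq:01}, $H_N[v_1]\le U^*\cH_1U+CN^{-2}(H_N[v_1]+N)$. Hence
$$\lambda_j(H_N[v_1])\le\lambda_j(\cH_1)+C/N\le\cE_0+C\Lambda\lesssim N.$$
Lemma \ref{lem:low} gives $\lambda_1(H_N[v_0])\ge\cE_0-1$. By Lemma \ref{lem:comp}, passing from $v_1$ to $v_0$ costs at most $C\Lambda N^{-1}\log N\lesssim\eps$.
\end{proof}

\subsection{Conclusion of Theorem \ref{thm:main}}
By Lemma \ref{lem:one}, $\lambda_j(A)=1+\nu_j(1+O(\tau))$ for both $\Phi_0$ and $\Phi_1$, uniformly in $j$. Apply Lemma \ref{lem:low}, and Lemma \ref{lem:up} with $\mathfrak V$ spanned by the first $j$ eigenvectors of $A$. For some $\delta_3>0$ and all $j$ with $\nu_j\le\delta_3N$, we obtain
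$$|\lambda_j(H_N[v_0])-\cE_0-\nu_j|\lesssim(1+\nu_j)^{3/2}N^{-1/2}+\tau\nu_j .$$
Subtract the case $j=1$, use $\nu_j\ge e_1$ for $j\ge2$, and let $m\to\infty$. This proves \eqref{eq:main} when $\nu_j\le\delta_3N$.

If $\nu_j>\delta_3N$, then Lemma \ref{lem:low} and the upper bound for $j=1$ give $\lambda_j(H_N)-\lambda_1(H_N)\ge\frac14\min\{\delta_1,\delta_3\}N$. So the theorem holds with any $\delta_0<\frac14\min\{\delta_1,\delta_3\}$. \qed

\section{Optimality of the error}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} by arranging that $e_2=2e_1$. The form $\cC$ then couples states of equal energy, and so it shifts eigenvalues already at first order.

\medskip\noindent{\bf A resonant trap.} Let $h_*=-\Delta+1+x_1^2+9x_2^2+9x_3^2$, where $x_1,x_2,x_3$ now denote the coordinates in $\R^3$. Its three lowest eigenvalues are simple and have spacing $2$. Let $u_0>0,u_1,u_2$ be the corresponding real normalized eigenfunctions. Then
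\begin{equation}\label{eq:coupling}
\int u_0u_1^2u_2\ne0,\quad\text{because}\quad\int_\R x^2(2x^2-1)e^{-2x^2}\dd x=\frac18\sqrt{\frac\pi2}.
\end{equation}
Put $g=u_2^2-2u_1^2+u_0^2$ and $h=h_*+\epsilon g$, with $|\epsilon|$ small. First-order perturbation theory and $D_\infty^2\le E_\infty^2\le D_\infty^2+C\ao D_\infty$ give
$$e_2-2e_1=\epsilon\int g^2+O(\epsilon^2+\ao).$$
The left side is continuous in $\epsilon$, by the argument of Lemma \ref{lem:one}. So for every small $\ao>0$ there is $\epsilon=O(\ao)$ with $e_2=2e_1$. We make this choice. Let $V$ be compactly supported with scattering length $\ao$, so that $\tau=O(N^{-2})$.

\medskip\noindent{\bf The coupling.} Take $\Phi=\Phi_1$. Let $w_1,w_2$ be the first two real normalized eigenfunctions of $E$, and put $b_l=b(w_l)$, $c_l=cw_l$ and $s_l=sw_l$. Write $|n_1,n_2\ra$ for the state with these occupation numbers of $w_1,w_2$ and no other quasi-particles. Set
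$$\eta_\pm=\frac{|2n,n\ra\pm|2n-2,n+1\ra}{\sqrt2}.$$
The form $\cC$ is a sum of terms of degree one and three in $b,b^*$, with real coefficients. Its expectation in each of the two states vanishes, and only $b_2^*b_1b_1$ and its adjoint connect them. Hence
$$\cC(\eta_\pm)=\pm\Gamma\sqrt{2n(2n-1)(n+1)},$$
where $\Gamma$ does not depend on $n$. By \eqref{eq:C},
$$\Gamma=\iint\Phi(x-y)\varphi(x)c_1(x)c_1(y)c_2(y)\,\dd x\dd y-\la c_2,c_1\ra\la u_*,c_1\ra+\Gamma'.$$
Here $\Gamma'$ is a fixed finite sum of terms of the same two types, each containing at least one factor $s_1$ or $s_2$.

The following bounds are uniform for small $\ao$ and large $N$. We have $\|\varphi\|_\infty\le Ce^\mu\le C$. So $\|K\|=O(\ao)$, and $D$ differs from $h_*-\lambda_1(h_*)$ by $O(\ao)$ in norm. By \eqref{eq:BdG},
$$(D-\tilde e_l)c_l=(D+\tilde e_l)s_l=-K(c_l+s_l),\qquad\|c_l\|^2=1+\|s_l\|^2,$$
and $\tilde e_l=2l+O(\ao)$. For suitable signs of $w_l$, it follows that $\varphi-u_0$, $c_l-u_l$ and $s_l$ are $O(\ao)$ in $H^1$. Since $\Phi/(8\pi\ao)$ is an approximate identity,
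$$\limsup_{N\to\infty}\Big|\frac\Gamma{8\pi\ao}-\int u_0u_1^2u_2\Big|=O(\ao),$$
uniformly in $m$ and with a constant independent of $V$. By \eqref{eq:coupling}, we can fix $\ao$ such that $|\Gamma|\ge\Gamma_*>0$ for all large $N$.

\medskip\noindent{\bf Conclusion of Theorem \ref{thm:sharp}.} Fix $n\ge1$, let $\nu=4ne_1$, and let $j$ be the smallest index with $\nu_j=\nu$. Choose $\eta_*\in\{\eta_+,\eta_-\}$ with $\cC(\eta_*)\le-\Gamma_*n^{3/2}$. Let $\mathfrak V$ be spanned by $\eta_*$ and the first $j-1$ eigenvectors of $A$.

We have $\la A\ra_{\eta_*}=1+\nu+O_n(N^{-2})$, while the first $j-1$ eigenvalues of $A$ stay a fixed distance below $1+\nu$. The maximum in Lemma \ref{lem:up} is therefore $1+\nu+N^{-1/2}\cC(\eta_*)+O_n(N^{-1})$. We apply that lemma with $\Lambda=\nu+2$, subtract the lower bound on $\lambda_1$ from Lemma \ref{lem:low}, and let $m\to\infty$. This gives
$$\limsup_{N\to\infty}\sqrt N\big(\lambda_j(H_N)-\lambda_1(H_N)-\nu_j\big)\le-\Gamma_*n^{3/2}+Cn,$$
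with $C$ independent of $n$. Since $\nu_j=4ne_1$, the theorem follows by taking all sufficiently large $n$. \qed

\end{document}
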